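\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\voa}{vertex operator algebra}
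\newcommand{\strathol}{strongly rational, holomorphic}

\begin{document}

\title[Deep Holes in Arbitrary Central Charge]{Deep Holes in Arbitrary Central Charge:\\The Covering Radius of Holomorphic Vertex Operator Algebras and Unimodular Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every irreducible twisted module of a \strathol{} \voa{} of central charge $c$ has conformal weight at most $c/16$. The bound is attained exactly by the lifts of $-1$ on lattice \voa{}s. The same argument proves that the dual of an even lattice of rank $n$ has covering radius at most $\sqrt{n/8}$, with equality if and only if the lattice contains $n$ orthogonal roots. In particular, $\Z^n$ is the unique unimodular lattice of rank $n$ with the largest covering radius. As an application we obtain Minkowski's conjecture on Euclidean minima for all totally real number fields of narrow class number $1$.
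\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1982, Conway, Parker and Sloane proved that the Leech lattice $\Lambda$ has covering radius $\sqrt{2}$ \cite{CPS82}. They sorted the points at this distance from $\Lambda$, the deep holes, into $23$ orbits, one for each Niemeier lattice with roots. Borcherds later found a proof without case distinctions \cite{Bor85}. Both arguments depend on features of dimension $24$. In higher rank the even unimodular lattices are too numerous to be listed, and we know of no earlier sharp bound for their covering radii.

Distances to a lattice have a counterpart in the theory of \voa{}s. If $V$ is \strathol{} and $g$ is an automorphism of finite order, then there is a unique irreducible $g$-twisted module $V(g)$. For the \voa{} $V_L$ of an even unimodular lattice $L$ and the inner automorphism given by a vector $v$, its conformal weight is
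\begin{equation*}
\rho(V(g))=\dist(v,L)^2/2.
\end{equation*}
So $\rho(V(g))$ measures the depth of $g$, and its supremum plays the role of the covering radius. M\"oller and Scheithauer developed this analogy in central charge $24$. They introduced generalised deep holes \cite{MS23}, classified those of $V_\Lambda$ of positive rank by their hole diagrams, and deduced the classification of the \strathol{} \voa{}s of central charge $24$ with $V_1\neq\{0\}$ \cite{MS24}.

In this paper we determine, in every central charge and every rank, how deep a hole can be and which holes are the deepest. No classification of \voa{}s or lattices is used.

\medskip

Our main result is the following (see Theorems~\ref{thm:bound} and~\ref{thm:deepest}):
\begin{thm*}[Covering Radius Theorem]
Let $V$ be a \strathol{} \voa{} of central charge $c>0$ and $g$ an automorphism of $V$ of finite order. Then
\begin{equation*}
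\rho(V(g))\leq\frac{c}{16}.
\end{equation*}
Equality holds if and only if $V$ is the \voa{} of an even unimodular lattice and $g$ is conjugate to a lift of $-1$.
\end{thm*}

We do not assume that $V$ is unitary. The bound also holds for the twisted sectors that are induced from a strongly rational subalgebra and need not come from any automorphism (see Theorem~\ref{thm:defect}).

For lattices we prove a statement that does not require unimodularity. We write $\mu(L)$ for the covering radius of a lattice $L$ and $L'$ for its dual (see Theorem~\ref{thm:lattice} and Corollary~\ref{cor:integral}).
\begin{thm*}[Covering Radius of Dual Lattices]
Let $L$ be a positive-definite lattice of rank $n\geq1$.
\begin{enumerate}
\item If $L$ is even, then $\mu(L')^2\leq n/8$, with equality if and only if $L$ contains $n$ pairwise orthogonal roots.
\item If $L$ is integral, then $\mu(L')^2\leq n/4$, with equality if and only if $L\cong\Z^n$.
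\end{enumerate}
\end{thm*}

This has a consequence in number theory. Minkowski's conjecture on products of inhomogeneous linear forms predicts that the Euclidean minimum of a totally real number field $K$ of degree $n$ and discriminant $D_K$ is at most $2^{-n}\sqrt{D_K}$. It is known for $n\leq10$ (see \cite{McM05,KR22} and the references there) and for some special families of fields \cite{BN05,Bay06}. We obtain (see Theorem~\ref{thm:mink}):
\begin{thm*}[Euclidean Minima]
Minkowski's conjecture holds for every totally real number field whose different has a totally positive generator. In particular, it holds for all totally real fields of narrow class number $1$, of any degree.
\end{thm*}

We sketch the argument. The character of $V(g)$ has non-negative coefficients, and its image under $\tau\mapsto-1/\tau$ is a trace over $V$ and hence periodic. We use nothing else. After a rescaling and division by a suitable eta quotient, the periodicity turns the character into a holomorphic function $H$ on the strip $|\Im u|<\pi/2$. The positivity becomes the inequality $|H(\xi+\pi\i/2)|\leq H(\xi)$ for real $\xi\neq0$. If $\rho(V(g))\geq c/16$, then $H$ is bounded and has the same limit at both ends of the strip. Cauchy's theorem then forces $H$ to be constant, which determines the character completely.

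\medskip

We compare this with earlier work. For an involution the bound $c/16$ follows from the valence formula for $\Gamma_0(2)$, but for automorphisms of higher order the valence formula gives bounds that grow with the order. Likewise, modular forms bound the distance from a unimodular lattice to special points of order $2$. This is Elkies' characterisation of $\Z^n$ by its shadow \cite{Elk95}, which H\"ohn extended to vertex operator superalgebras \cite{Hoe97}. Elkies' theorem is the case of part~(2) above in which $L$ is unimodular and only half of a characteristic vector is considered. A doubling argument (cf.\ \cite{GMR05}) passes from points of order $2$ to arbitrary points, at the cost of a factor $4/3$ in the squared distance. The analogue of part~(1) for doubly even binary codes is a case of Delsarte's bound \cite{Del73}.

Unimodular lattices are stable. Shapira and Weiss showed that Minkowski's conjecture would follow from the bound $\mu(L)^2\leq n/4$ for all stable lattices \cite{SW16}, and part~(2) proves this bound for the integral ones. For general stable lattices Regev and Stephens-Davidowitz \cite{RS24} proved $\mu(L)=O(\sqrt{n}\log n)$, and $\mu(L)=O(\sqrt{n})$ given the slicing theorem \cite{KL25}. The passage from covering radii to Euclidean minima is Bayer-Fluckiger's method of ideal lattices \cite{Bay06}.

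Our analytic argument belongs to the circle of ideas around the linear programming bound \cite{CE03}, Viazovska's contour integrals \cite{Via17} and Maz\'a\v{c}'s analytic functionals \cite{Maz17}. Such functionals were applied to characters in \cite{HMR19,CMW23}. To our knowledge the three theorems above, and Theorem~\ref{thm:rigid} on which they rest, are new.

We also say what is not proved here. The bounds are optimal in every central charge and rank, but not for every single lattice or \voa{}. In particular, they do not recover $\mu(\Lambda)=\sqrt{2}$. Nor do we settle the main question left open by \cite{MS24}, the uniqueness of the moonshine module (see \cite{CC26} for a recent approach).

\subsection*{Outline}
In Section~\ref{sec:prelim} we collect the facts on twisted modules and lattice \voa{}s that we need.

In Section~\ref{sec:rigid} we prove a rigidity theorem for powers of a Jacobi theta function.

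In Section~\ref{sec:lattices} we apply it to lattices and number fields.

In Section~\ref{sec:voa} we bound the conformal weights of twisted modules and classify the deepest holes.

\section{Vertex Operator Algebras and Their Twisted Modules}\label{sec:prelim}

In this section we fix the notation and state the results from the literature that are used in Section~\ref{sec:voa}.

\medskip

A \voa{} is \emph{strongly rational} if it is simple, rational, $C_2$-cofinite, self-contragredient and of CFT-type. It is \emph{holomorphic} if it has no irreducible module other than itself. Throughout, $V$ is \strathol{} of central charge $c>0$. Then $c$ is a multiple of $8$. For a module or twisted module $M$ we write
\begin{equation*}
\ch_M(\tau)=\tr_M\e^{2\pi\i\tau(L_0-c/24)},\qquad\tau\in\H,
\end{equation*}
and we denote by $\rho(M)$ the smallest eigenvalue of $L_0$ on $M$.

\subsection{Twisted Modules}

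\begin{prop}[\cite{Zhu96,DLM00}]\label{prop:dlm}
Let $g\in\Aut(V)$ have finite order. Up to isomorphism there is exactly one irreducible $g$-twisted $V$-module $V(g)$. Its conformal weight is rational, its character converges on $\H$, and
\begin{equation*}
\ch_{V(g)}(-1/\tau)=\kappa\,\tr_V g^{\pm1}\e^{2\pi\i\tau(L_0-c/24)}
\end{equation*}
for some constant $\kappa\neq0$.
\end{prop}
The sign in the exponent depends on the convention for twisted modules and does not matter here. For $g=\mathrm{id}$ the proposition gives $\ch_V(\i t)=O(\e^{\pi c/12t})$ as $t\to0$. Hence there is a constant $C$ with
\begin{equation}\label{eq:growth}
\sum_{m\geq0}\dim(V_m)\,r^m\leq\e^{C/(1-r)}\qquad\text{for }0\leq r<1.
\end{equation}

\subsection{Lattice Vertex Operator Algebras}

All lattices in this paper are positive-definite. The bilinear form is written $\langle\cdot,\cdot\rangle$, and a \emph{root} is a vector $\alpha$ with $\langle\alpha,\alpha\rangle=2$.

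Let $L$ be even and unimodular of rank $c$. Then $V_L$ is \strathol{} of central charge $c$, and $\h=L\otimes_\Z\C$ is a Cartan subalgebra of $(V_L)_1$. The isometry $-1$ of $L$ lifts to an involution $\theta$ of $V_L$, and
\begin{equation}\label{eq:theta}
\rho(V_L(\theta))=c/16
\end{equation}
(see \cite{FLM88}). An automorphism of $V_L$ that acts trivially on $\h$ has the form $\e^{h_0}$ with $h\in\h$ (see \cite{DN99}, Lemma~2.5).

Lattice \voa{}s are recognised by their weight-$1$ space:
\begin{prop}[\cite{DM04}]\label{prop:dm}
The Lie algebra $V_1$ is reductive of rank at most $c$. Its rank equals $c$ if and only if $V\cong V_L$ for an even unimodular lattice $L$.
\end{prop}
The automorphisms $\e^{v_0}$, $v\in V_1$, are defined on all of $V$. So any two Cartan subalgebras of $V_1$ are conjugate under $\Aut(V)$. In particular, $V_L$ determines $L$ up to isomorphism.

\subsection{Subalgebras}\label{sec:sub}

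Let $U$ be strongly rational with irreducible modules $U_0=U,U_1,\ldots,U_s$. Their conformal weights are rational \cite{DLM00}. Their trace functions $Z_i(u,\tau)$, $u\in U$, are linearly independent and transform under $\tau\mapsto-1/\tau$ with a constant matrix $(S_{ik})$ \cite{Zhu96}. In particular, $\ch_{U_i}(-1/\tau)=\sum_kS_{ik}\ch_{U_k}(\tau)$. If $U_i\boxtimes U_j\cong\bigoplus_lN_{ij}^lU_l$, then $S_{0k}\neq0$ and
\begin{equation}\label{eq:verlinde}
\sum_lN_{ij}^lS_{lk}=\frac{S_{ik}S_{jk}}{S_{0k}}
\end{equation}
for all $i,j,k$. This is the Verlinde formula \cite{Hua08}.

\section{A Rigidity Theorem}\label{sec:rigid}

In this section we prove the analytic statement from which all our results follow.

\medskip

For $\tau\in\H$ put $q=\e^{\pi\i\tau}$ and
\begin{align*}
\vartheta_2(\tau)&=\sum_{k\in\Z}\e^{\pi\i\tau(k+1/2)^2}=\frac{2\eta(2\tau)^2}{\eta(\tau)},\\
\vartheta_4(\tau)&=\sum_{k\in\Z}(-1)^kq^{k^2}=\prod_{k\geq1}\frac{1-q^k}{1+q^k}.
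\end{align*}
Neither function has a zero on $\H$, and
\begin{equation}\label{eq:thetatrafo}
\vartheta_2(\tau\pm1)=\e^{\pm\pi\i/4}\vartheta_2(\tau),\qquad\vartheta_2(-1/\tau)=(\tau/\i)^{1/2}\vartheta_4(\tau).
\end{equation}
We call a holomorphic function $G$ on the unit disc \emph{moderate} if $|G(q)|\leq\e^{C/(1-|q|)}$ for some constant $C$. Products of moderate functions are moderate. The function $1/\vartheta_4$ of $q$ is moderate because
\begin{equation*}
\sum_{k\geq1}\log\frac{1+r^k}{1-r^k}=2\sum_{j\text{ odd}}\frac{r^j}{j(1-r^j)}\leq\frac{2}{1-r}\sum_{j\text{ odd}}\frac{1}{j^2}\qquad\text{for }0\leq r<1.
\end{equation*}

\begin{thm}[Rigidity]\label{thm:rigid}
Let $n$ be a positive integer and $F$ a holomorphic function on $\H$ with the following properties:
\begin{enumerate}
\item[(a)] $F(\i t)$ is real and $|F(\i t\pm1)|\leq F(\i t)$ for all $t>0$,
\item[(b)] $F(-1/\tau)=(\tau/\i)^{n/2}G(\e^{\pi\i\tau})$ for a moderate function $G$,
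\item[(c)] $F(\tau)\e^{-\pi\i\tau n/4}$ converges to a finite limit as $\Im\tau\to\infty$, uniformly in $|\Re\tau|\leq1$.
\end{enumerate}
Then $F$ is a constant multiple of $\vartheta_2^n$.
\end{thm}

\subsection{The Modular Lambda Function}

We recall some classical facts (see, e.g., Chapter~7 in \cite{Ahl79}). The modular lambda function satisfies $\lambda(\tau)=16q+O(q^2)$ and
\begin{equation}\label{eq:lambda}
\lambda(\tau\pm1)=\frac{\lambda(\tau)}{\lambda(\tau)-1},\qquad\lambda(-1/\tau)=1-\lambda(\tau).
\end{equation}
The domain
\begin{equation*}
\Omega=\{\tau\in\H\,|\,|\Re\tau|<1,\ |\tau\pm1/2|>1/2\}
\end{equation*}
is invariant under $\tau\mapsto-1/\tau$, and $\lambda$ maps it biholomorphically onto $\C\setminus((-\infty,0]\cup[1,\infty))$. The positive imaginary axis goes to $(0,1)$. The two vertical sides of $\Omega$ correspond to the two sides of the cut $(-\infty,0)$, and the two semicircles to the two sides of the cut $(1,\infty)$. The cusps $\i\infty$, $0$ and $\pm1$ correspond to $0$, $1$ and $\infty$.

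The map $\tau\mapsto q$ glues the two vertical sides and fills in the cusp $\i\infty$. Hence there is a holomorphic function $Q$ from $\C\setminus[1,\infty)$ to the unit disc, the nome, with $Q(0)=0$ and $Q(\lambda(\tau))=\e^{\pi\i\tau}$ for all $\tau$ in $\Omega$ or on its vertical sides.

\begin{lem}\label{lem:nome}
As $x\to\infty$ in $\C\setminus(-\infty,0]$, we have $(1-|Q(1-x)|)^{-1}=O(\log|x|)$.
\end{lem}
\begin{proof}
Write $1-x=\lambda(\tau)$ with $\tau$ in $\Omega$ or on a vertical side. For large $|x|$ the point $\tau$ is close to $\pm1$, so that $\tau=\pm1-1/\sigma$ with $|\Re\sigma|\leq1$ and $\Im\sigma$ large. By \eqref{eq:lambda} we have $\lambda(\sigma)=1/x$. Hence $\Im\sigma\sim\pi^{-1}\log|x|$ and $\Im\tau=\Im\sigma/|\sigma|^2\sim\pi/\log|x|$. The claim follows from $|Q(1-x)|=\e^{-\pi\Im\tau}$.
\end{proof}

\subsection{Proof of the Rigidity Theorem}

Let $F$ be as in Theorem~\ref{thm:rigid} and put
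\begin{equation*}
R=F/\vartheta_2^n.
\end{equation*}
We have to show that $R$ is constant. By (a) and \eqref{eq:thetatrafo},
\begin{equation}\label{eq:ineq}
|R(\i t\pm1)|\leq R(\i t)\qquad\text{for }t>0.
\end{equation}
By (c), $R(\tau)$ tends to a limit $a$ as $\Im\tau\to\infty$ in $|\Re\tau|\leq1$. By (b) and \eqref{eq:thetatrafo}, $R(-1/\tau)=P(\e^{\pi\i\tau})$ with the moderate function $P=G/\vartheta_4^n$.

\begin{lem}\label{lem:strip}
There is a bounded holomorphic function $H$ on the strip $|\Im u|<\pi/2$ with the following properties:
\begin{enumerate}
\item $H$ extends continuously to the closed strip without the points $\pm\pi\i/2$,
\item $H(u)\to a$ uniformly as $|\Re u|\to\infty$,
\item if $\xi\in\R\setminus\{0\}$ and $t>0$ is defined by $\lambda(\i t)=1/\cosh^2\xi$, then $H(\xi)=R(\i t)$, and $H(\xi+\pi\i/2)$ equals $R(\i t+1)$ or $R(\i t-1)$.
\end{enumerate}
\end{lem}
\begin{proof}
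The function
\begin{equation*}
r(x)=P(Q(1-x))
\end{equation*}
is holomorphic on $\C\setminus(-\infty,0]$. For $\tau\in\Omega$ we have $-1/\tau\in\Omega$ and $\lambda(-1/\tau)=1-\lambda(\tau)$, so that
\begin{equation*}
r(\lambda(\tau))=P(\e^{-\pi\i/\tau})=R(\tau).
\end{equation*}
It follows that $r(x)\to a$ as $x\to0$ and that $r$ has continuous boundary values on both sides of $(-\infty,0)$. By \eqref{eq:lambda} the two boundary values at the point $\lambda(\i t)/(\lambda(\i t)-1)$ are $R(\i t+1)$ and $R(\i t-1)$.

The function $R(\i t)=r(\lambda(\i t))$ is bounded on $(0,\infty)$ since it tends to $r(1)$ as $t\to0$ and to $a$ as $t\to\infty$. By \eqref{eq:ineq} the boundary values of $r$ are then bounded, too. As $P$ is moderate, Lemma~\ref{lem:nome} shows that $r$ grows at most polynomially as $x\to\infty$. So $f(z)=r(z^2)$ is holomorphic for $\Re z>0$, continuous for $\Re z\geq0$, bounded on the imaginary axis and of polynomial growth. By the Phragm\'en--Lindel\"of principle $f$ is bounded.

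For real $\xi$ and $y$ we have
\begin{equation*}
\cosh(\xi+\i y)=\cosh\xi\cos y+\i\sinh\xi\sin y.
\end{equation*}
This has positive real part if $|y|<\pi/2$. In the closed strip it vanishes only at $\pm\pi\i/2$, and its absolute value is at least $|\sinh\xi|$. Hence $H(u)=f(1/\cosh u)$ is bounded and holomorphic and satisfies (1) and (2). Finally, if $x=1/\cosh^2\xi$, then
\begin{equation*}
\frac{1}{\cosh^2(\xi+\pi\i/2)}=-\frac{1}{\sinh^2\xi}=\frac{x}{x-1},
\end{equation*}
which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We apply Cauchy's theorem to $H$ on the rectangle $[-T,T]\times[0,y]$ and let $y$ increase to $\pi/2$. Since $H$ is bounded, dominated convergence gives
\begin{equation*}
\int_{-T}^{T}\big(H(\xi)-H(\xi+\pi\i/2)\big)\,d\xi=\i\int_0^{\pi/2}\big(H(-T+\i y)-H(T+\i y)\big)\,dy.
\end{equation*}
By part~(2) of Lemma~\ref{lem:strip} the right-hand side tends to $0$ as $T\to\infty$. By part~(3) and \eqref{eq:ineq},
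\begin{equation*}
\Re H(\xi+\pi\i/2)\leq|H(\xi+\pi\i/2)|\leq H(\xi)\qquad\text{for }\xi\neq0.
\end{equation*}
So the real part of the integrand on the left is non-negative and continuous for $\xi\neq0$, and its integral over $\R$ is zero. Both inequalities are therefore equalities, i.e.\
\begin{equation*}
H(\xi+\pi\i/2)=H(\xi)\qquad\text{for }\xi\neq0.
\end{equation*}

The function $H(u)-H(u-\pi\i/2)$ is holomorphic for $0<\Im u<\pi/2$ and extends continuously by $0$ to the half-line $\pi\i/2+\R_{>0}$. By the reflection principle it vanishes identically. Hence $H$ extends to a bounded entire function of period $\pi\i/2$, which is constant by Liouville's theorem. So $R$ is constant on the imaginary axis and therefore on $\H$.
\end{proof}

\section{Deep Holes of Lattices}\label{sec:lattices}

In this section we bound the covering radius of the dual of an even lattice, describe the holes at which the bound is attained and derive the application to number fields.

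\subsection{The Covering Radius}

We need an elementary fact about roots.
\begin{lem}\label{lem:roots}
Let $L$ be an even lattice of rank $n$ with set of roots $\Phi$, and let $\varepsilon\colon L\to\{\pm1\}$ be a homomorphism with $\sum_{\alpha\in\Phi}\varepsilon(\alpha)=-2n$. Then there are pairwise orthogonal roots $\beta_1,\ldots,\beta_n$ with $\varepsilon(\beta_i)=-1$ for all $i$.
\end{lem}
\begin{proof}
Suppose that $\beta\in\Phi$ satisfies $\varepsilon(\beta)=-1$. The reflection in $\beta$ permutes the roots $\alpha$ with $\langle\alpha,\beta\rangle=\pm1$. It sends such a root to $\alpha\mp\beta$ and so changes the sign of $\varepsilon(\alpha)$. These roots therefore contribute $0$ to the sum, and
\begin{equation*}
\sum_{\alpha\in\Phi}\varepsilon(\alpha)=-2+\sum_{\alpha\in\Phi\cap\beta^\perp}\varepsilon(\alpha).
\end{equation*}
We repeat this in $L\cap\beta^\perp$ until no root with $\varepsilon=-1$ is left. If it takes $k$ steps, we have found $k\leq n$ orthogonal roots with $\varepsilon=-1$, and the sum is at least $-2k$. Hence $k=n$.
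\end{proof}

\begin{thm}[Covering Radius of Dual Lattices]\label{thm:lattice}
Let $L$ be an even lattice of rank $n\geq1$ and $v\in L\otimes_\Z\R$. Then
\begin{equation*}
\dist(v,L')^2\leq n/8.
\end{equation*}
Equality holds if and only if $L$ contains pairwise orthogonal roots $\beta_1,\ldots,\beta_n$ with $\langle v,\beta_i\rangle\in1/2+\Z$ for all $i$. In particular, $\mu(L')^2=n/8$ if and only if $L$ contains $n$ pairwise orthogonal roots.
\end{thm}
\begin{proof}
Suppose that $\dist(v,L')^2\geq n/8$. We apply Theorem~\ref{thm:rigid} to
\begin{equation*}
F(\tau)=\sum_{x\in L'-v}\e^{2\pi\i\tau\langle x,x\rangle}.
\end{equation*}
Property (a) holds because the coefficients are positive. Property (c) holds by our assumption, and the limit is the number of $x\in L'-v$ with $\langle x,x\rangle=n/8$. Poisson summation gives $F(-1/\tau)=(\tau/\i)^{n/2}G(\e^{\pi\i\tau})$ with
\begin{equation*}
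G(q)=2^{-n/2}\det(L)^{1/2}\sum_{\alpha\in L}\e^{2\pi\i\langle\alpha,v\rangle}q^{\langle\alpha,\alpha\rangle/2}.
\end{equation*}
As $L$ is even, $G$ is a power series in $q$. Its coefficients grow polynomially, so that (b) holds as well. Hence $F=a\vartheta_2^n$, and $a\neq0$ since $F\neq0$. Comparing exponents we find that $\dist(v,L')^2=n/8$. This proves the inequality.

We also find that $\langle x,x\rangle\in n/8+\Z$ for all $x\in L'-v$. Applied to $x=-v$ and $x=\alpha-v$ this gives $2\langle\alpha,v\rangle\in\Z$ for all $\alpha\in L$. So $\varepsilon(\alpha)=\e^{2\pi\i\langle\alpha,v\rangle}$ takes values in $\{\pm1\}$. Moreover, $G=a\vartheta_4^n=a(1-2nq+\ldots)$ by \eqref{eq:thetatrafo}, which shows that the sum of $\varepsilon$ over the roots is $-2n$. Lemma~\ref{lem:roots} provides the roots $\beta_i$.

Conversely, given such roots, every $x\in L'-v$ satisfies $\langle x,\beta_i\rangle\in1/2+\Z$, so that
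\begin{equation*}
\langle x,x\rangle=\sum_{i=1}^n\langle x,\beta_i\rangle^2/2\geq n/8.
\end{equation*}
For the last assertion take $v=(\beta_1+\ldots+\beta_n)/4$.
\end{proof}

For example, the bound is attained by $D_4'$, $E_7'$ and $E_8$, whose squared covering radii are $1/2$, $7/8$ and $1$.

\begin{cor}\label{cor:integral}
Let $L$ be an integral lattice of rank $n\geq1$. Then $\mu(L')^2\leq n/4$, with equality if and only if $L\cong\Z^n$.
\end{cor}
\begin{proof}
The lattice $\sqrt{2}L$ is even with dual $L'/\sqrt{2}$. It contains $n$ orthogonal roots if and only if $L$ contains $\Z^n$ as a sublattice of full rank. Since $L$ is integral, this means that $L\cong\Z^n$.
\end{proof}

An even unimodular lattice of rank $n$ contains $n$ orthogonal roots if and only if it arises by Construction~A from a doubly even, self-dual binary code (see \cite{CS99}). Hence:
\begin{cor}
An even unimodular lattice of rank $n$ has covering radius at most $\sqrt{n/8}$. The value $\sqrt{n/8}$ is taken exactly by the lattices obtained from doubly even, self-dual codes by Construction~A.
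\end{cor}

\subsection{Euclidean Minima}

Let $K$ be a totally real number field of degree $n$ with ring of integers $\mathcal{O}_K$, different $\mathfrak{d}$ and discriminant $D_K=\Nm(\mathfrak{d})$. We identify $K\otimes_\Q\R$ with $\R^n$, so that the norm is the product of the coordinates. The \emph{Euclidean minimum} of $K$ is
\begin{equation*}
\sup_{x\in K}\inf_{y\in\mathcal{O}_K}|\Nm(x-y)|.
\end{equation*}

\begin{thm}[Euclidean Minima]\label{thm:mink}
Let $I$ be a fractional ideal of $K$ such that $I^2\mathfrak{d}$ has a totally positive generator. Then for every $x\in K\otimes_\Q\R$ there is a $y\in I$ with
\begin{equation*}
|\Nm(x-y)|\leq2^{-n}\Nm(I)\sqrt{D_K}.
\end{equation*}
In particular, if $\mathfrak{d}$ has a totally positive generator, then the Euclidean minimum of $K$ is at most $2^{-n}\sqrt{D_K}$. If $K$ has narrow class number $1$, the inequality holds for all $I$.
\end{thm}
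\begin{proof}
We argue as in \cite{Bay06}. Let $\delta$ be a totally positive generator of $I^2\mathfrak{d}$. The form $\langle x,y\rangle=\tr_{K/\Q}(xy/\delta)$ is positive-definite, and the dual of $I$ with respect to it is $\delta I^{-1}\mathfrak{d}^{-1}=I$. So $I$ is an integral, unimodular lattice. By Corollary~\ref{cor:integral} there is a $y\in I$ with $\langle x-y,x-y\rangle\leq n/4$. The inequality of arithmetic and geometric means gives $\Nm(x-y)^2/\Nm(\delta)\leq4^{-n}$. Finally, $\Nm(\delta)=\Nm(I)^2D_K$.
\end{proof}

\section{Deep Holes of Vertex Operator Algebras}\label{sec:voa}

In this section we prove the covering radius theorem, classify the automorphisms of maximal depth and extend the bound to twisted sectors that do not come from automorphisms. As before, $V$ is \strathol{} of central charge $c>0$.

\subsection{The Bound}

We first translate Theorem~\ref{thm:rigid} into a statement about characters.
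\begin{prop}\label{prop:char}
Let $Z(\tau)=\sum_hd_h\e^{2\pi\i\tau(h-c/24)}$ be a non-zero series converging on $\H$, where $d_h\geq0$ and $h$ runs through a closed, discrete subset of $\R$ that is bounded below. Suppose that
\begin{equation*}
Z(-1/\tau)=\sum_{m=0}^\infty a_m\e^{2\pi\i\tau(m-c/24)}\qquad\text{with }a_m=O(\dim(V_m)).
\end{equation*}
Then the smallest $h$ with $d_h\neq0$ is at most $c/16$. If it equals $c/16$, then
\begin{equation*}
Z(\tau)=d_{c/16}\frac{\eta(\tau)^c}{\eta(\tau/2)^c}\qquad\text{and}\qquad Z(-1/\tau)=2^{-c/2}d_{c/16}\frac{\eta(\tau)^c}{\eta(2\tau)^c}.
\end{equation*}
\end{prop}
\begin{proof}
Suppose that $d_h=0$ for all $h<c/16$. We apply Theorem~\ref{thm:rigid} with $n=c$ to
\begin{equation*}
F(\tau)=\eta(2\tau)^cZ(2\tau)=\prod_{k\geq1}(1-\e^{4\pi\i k\tau})^c\sum_hd_h\e^{4\pi\i\tau h}.
\end{equation*}
The product is positive on the imaginary axis and invariant under $\tau\mapsto\tau\pm1$. Together with $d_h\geq0$ this gives (a). Property (c) holds with limit $d_{c/16}$. The transformation law of $\eta$ gives
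\begin{equation*}
F(-1/\tau)=(\tau/\i)^{c/2}\,2^{-c/2}\prod_{k\geq1}(1-q^k)^c\sum_{m\geq0}a_mq^m,\qquad q=\e^{\pi\i\tau}.
\end{equation*}
The product is moderate because $\prod_k(1+|q|^k)\leq\e^{1/(1-|q|)}$, and the sum is moderate by \eqref{eq:growth}. So (b) holds, and $F$ is a multiple of $\vartheta_2^c=2^c\eta(2\tau)^{2c}/\eta(\tau)^c$. Comparing the limits in (c) yields the formula for $Z(\tau)$. In particular, $d_{c/16}\neq0$ since $Z\neq0$. The formula for $Z(-1/\tau)$ follows from the transformation law of $\eta$.
\end{proof}

\begin{thm}[Covering Radius Theorem]\label{thm:bound}
Let $g\in\Aut(V)$ have finite order. Then $\rho(V(g))\leq c/16$.
\end{thm}
\begin{proof}
We have $|\tr_{V_m}g^{\pm1}|\leq\dim(V_m)$. So by Proposition~\ref{prop:dlm} the character of $V(g)$ satisfies the assumptions of Proposition~\ref{prop:char}.
\end{proof}

\subsection{The Deepest Holes}

The following fact about symmetric pairs goes back to Cartan.
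\begin{lem}\label{lem:cartan}
Let $g$ be an involution of a complex reductive Lie algebra $\g$. Then $\tr_\g g\geq-\rk(\g)$. If equality holds, then $g$ acts as $-1$ on some Cartan subalgebra.
\end{lem}
\begin{proof}
Let $\g=\mathfrak{k}\oplus\mathfrak{p}$ be the decomposition into the eigenspaces for $1$ and $-1$, and let $\mathfrak{a}\subseteq\mathfrak{p}$ be a Cartan subspace. It consists of commuting semisimple elements, and its centraliser in $\g$ is $\mathfrak{a}\oplus\mathfrak{m}$ with $\mathfrak{m}\subseteq\mathfrak{k}$ (see \cite{KR71}). The involution interchanges the weight spaces of $\mathfrak{a}$ for opposite non-zero weights. Hence
\begin{equation*}
\tr_\g g=\dim(\mathfrak{m})-\dim(\mathfrak{a})\geq-\dim(\mathfrak{a})\geq-\rk(\g).
\end{equation*}
In the case of equality $\mathfrak{a}$ is a Cartan subalgebra.
\end{proof}

\begin{thm}[Classification of the Deepest Holes]\label{thm:deepest}
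Let $g\in\Aut(V)$ have finite order. Then $\rho(V(g))=c/16$ if and only if there are an even unimodular lattice $L$ and an isomorphism $V\cong V_L$ that takes $g$ to $\theta$. Hence the isomorphism classes of such pairs $(V,g)$ are in bijection with those of the even unimodular lattices of rank $c$.
\end{thm}
\begin{proof}
One direction is \eqref{eq:theta}. Suppose that $\rho(V(g))=c/16$. By Proposition~\ref{prop:char} the character of $V(g)$ is a multiple of $\eta(\tau)^c/\eta(\tau/2)^c$. So all eigenvalues of $L_0$ on $V(g)$ lie in $c/16+(1/2)\Z$.

Let $v\in V$ be non-zero and homogeneous with $gv=\e^{2\pi\i r}v$. Since $V$ is simple, some mode of $v$ acts non-trivially on $V(g)$. This mode changes the weight by an element of $\pm r+\Z$. Hence $r\in(1/2)\Z$, and $g^2=\mathrm{id}$.

The second formula in Proposition~\ref{prop:char}, Proposition~\ref{prop:dlm} and $V_0=\C\mathbf{1}$ now give
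\begin{equation*}
\sum_{m\geq0}(\tr_{V_m}g)\,x^m=\prod_{k\geq1}(1+x^k)^{-c}=1-cx+\ldots.
\end{equation*}
So $g$ is an involution of $V_1$ with trace $-c$. By Lemma~\ref{lem:cartan} and Proposition~\ref{prop:dm} we have $c\leq\rk(V_1)\leq c$. It follows that $V\cong V_L$ and that $g$ acts as $-1$ on a Cartan subalgebra. After conjugating $g$ we may assume that this subalgebra is $\h$. Then $\theta^{-1}g$ is trivial on $\h$, and so
\begin{equation*}
g=\theta\e^{h_0}=\e^{-h_0/2}\,\theta\,\e^{h_0/2}
\end{equation*}
for some $h\in\h$. The last assertion holds because $V_L$ determines $L$.
\end{proof}

In central charge $24$ there are thus exactly $24$ deepest holes, one for each Niemeier lattice, and they have weight $3/2$. The one belonging to the Leech lattice is the involution from which the moonshine module is constructed in \cite{FLM88}.

\subsection{Non-Invertible Symmetries}

Let $U$ be a strongly rational vertex operator subalgebra of $V$ with the same Virasoro vector. Examples are the fixed-point subalgebras of finite groups of automorphisms \cite{Rie26}, but in general $U$ is not of this form. For a $U$-module $X$ the induced module $V\boxtimes_UX$ takes the place of a twisted module. It is the twisted sector of a topological defect of $V$ that need not be invertible.

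\begin{thm}\label{thm:defect}
Let $U\subseteq V$ be as above and $X$ an irreducible $U$-module. Then $\rho(V\boxtimes_UX)\leq c/16$.
\end{thm}
\begin{proof}
In the notation of Section~\ref{sec:sub} let $X=U_j$ and $V\cong\bigoplus_im_iU_i$. As $V$ is holomorphic, its trace function is invariant under $\tau\mapsto-1/\tau$ up to a constant $\kappa$ \cite{Zhu96}. We restrict it to $U$ and use the linear independence of the $Z_k$. This gives
\begin{equation*}
\sum_im_iS_{ik}=\kappa m_k\qquad\text{for all }k.
\end{equation*}
The character $Z=\sum_{i,l}m_iN_{ij}^l\ch_{U_l}$ of $V\boxtimes_UX$ has non-negative coefficients, and it is non-zero since $m_0\geq1$. By \eqref{eq:verlinde},
\begin{equation*}
Z(-1/\tau)=\sum_{i,k}m_i\frac{S_{ik}S_{jk}}{S_{0k}}\ch_{U_k}(\tau)=\kappa\sum_k\frac{S_{jk}}{S_{0k}}\,m_k\ch_{U_k}(\tau).
\end{equation*}
The right-hand side is the graded trace on $V$ of an operator that acts by a scalar on each of the finitely many $U$-isotypic components. Its coefficients are therefore $O(\dim(V_m))$, and Proposition~\ref{prop:char} applies.
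\end{proof}

\end{document}
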